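\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]

\DeclareMathOperator{\tr}{tr}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\e}{\varepsilon}
\newcommand{\acts}{\curvearrowright}
\let\phi\varphi

\title{Entropy of IID markings and Gottschalk's conjecture\\ for groups with the Haagerup property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

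\begin{abstract}
Let $G$ be a locally compact second countable unimodular group with the Haagerup property. We prove that an IID marking of an invariant point process on $G$ cannot be encoded by marks of smaller Shannon entropy. It follows that Bernoulli shifts over a countably infinite group with the Haagerup property are classified by their base entropy. As applications we prove Gottschalk's surjunctivity conjecture, Kaplansky's direct finiteness conjecture over every field, and L\"uck's determinant conjecture for these groups. Soficity is not assumed, so the results cover Thompson's groups and the simple groups of Burger and Mozes. The proof orders the points of the process by a Gaussian height function. We show that this order obeys the chain rule for information with no contribution from infinity, and we conclude by mass transport.
\end{abstract}

\section{Introduction}

There are two basic ways to measure how much it takes to generate a probability measure preserving (pmp) action of a countable group $\Gamma$. The \emph{cost} \cite{Gaboriau} is the least density of edges needed to connect its orbits. The \emph{Rokhlin entropy} of an ergodic action \cite{SewardKrieger} is the infimum of the Shannon entropies of its generating partitions. For both invariants the central examples are the Bernoulli shifts $\Gamma \acts (L,\lambda)^\Gamma$. Their counterparts for a locally compact second countable unimodular (lcscu) group are the IID markings of invariant point processes.

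IID markings have the largest cost among free actions \cite{AbertWeiss, AbertMellick}. Fixed price one can therefore be proved by connecting them cheaply, as is done in \cite{FMW, Mellick, Slutsky}. Cost does not depend on the distribution $\lambda$ of the marks, however. Rokhlin entropy is expected to recover the Shannon entropy $H(\lambda)$, and here the difficulty is the lower bound: one must rule out every more economical encoding of the marks. This is classical for amenable groups \cite{OrnsteinWeiss}. For sofic groups it follows from the work of Bowen \cite{Bowen} and Kerr and Li \cite{KerrLi}, which counts models of the action on finite approximations of the group. Seward \cite{SewardKrieger} showed that the lower bound for a given group implies the conjectures of Gottschalk and Kaplansky for that group.

In this paper we prove the lower bound from an analytic hypothesis, without any finite approximations.

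\begin{defn}
An lcscu group $G$ has the \emph{Haagerup property} if there are continuous positive definite functions $\phi_n$ on $G$ which vanish at infinity, equal one at the identity, and converge to one uniformly on compact sets.
\end{defn}

We write $0$ for the identity of $G$ and $\Pi_0$ for the Palm version of a point process $\Pi$. The other terms in our main result are defined in Section \ref{background}.

\begin{thm}\label{main}
Let $G$ be an lcscu group with the Haagerup property, and let $\Pi$ be an invariant point process on $G$ of finite nonzero intensity. Mark the points of $\Pi$ independently with distribution $\lambda$. Then every generating factor marking $\eta$ satisfies
\[
H(\eta_0 \mid \Pi_0) \geq H(\lambda).
\]
\end{thm}

A countable group is itself an invariant point process, and in that case we deduce:

\begin{thm}\label{countable}
Let $\Gamma$ be a countably infinite group with the Haagerup property.
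\begin{enumerate}
\item The Bernoulli shift $\Gamma \acts (L,\lambda)^\Gamma$ has Rokhlin entropy $H(\lambda)$.
\item Two Bernoulli shifts over $\Gamma$ are isomorphic if and only if their bases have the same Shannon entropy.
\item For every finite set $K$, every injective continuous equivariant map $K^\Gamma \to K^\Gamma$ is surjective.
\item For every field $k$, if $a, b$ are square matrices over $k[\Gamma]$ with $ab = 1$, then $ba = 1$.
\end{enumerate}
\end{thm}

The ``if'' direction of (2) holds for all countably infinite groups, by a theorem of Seward \cite{SewardIso}. Item (3) is Gottschalk's surjunctivity conjecture \cite{Gottschalk}, and item (4) is Kaplansky's direct finiteness conjecture in its matrix form. For sofic groups they are due to Gromov and Weiss \cite{Gromov, Weiss} and to Elek and Szab\'o \cite{ElekSzabo1} respectively.

The same method proves L\"uck's determinant conjecture \cite[Chapter 13]{Luck} for these groups. The sofic case is again due to Elek and Szab\'o \cite{ElekSzabo2}.

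\begin{thm}\label{determinant}
Let $\Gamma$ be a countable group with the Haagerup property. Then every matrix over $\ZZ[\Gamma]$ has Fuglede--Kadison determinant at least one.
\end{thm}

By work of Schick \cite{Schick}, this implies L\"uck approximation for $\ell^2$-Betti numbers along any chain of normal subgroups with trivial intersection whose quotients have the Haagerup property.

Groups with the Haagerup property include:
\begin{enumerate}
\item amenable groups, $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$, automorphism groups of locally finite trees, and closed subgroups of finite products of these \cite{CCJJV},
\item groups acting metrically properly on CAT(0) cube complexes \cite{NibloReeves, CCJJV}, among them the finitely presented simple groups of Burger and Mozes \cite{BurgerMozes}, and
\item Thompson's groups $F$, $T$ and $V$ \cite{Farley}.
\end{enumerate}
To our knowledge it is open whether all groups with the Haagerup property are sofic, and Theorems \ref{countable} and \ref{determinant} are new already for $T$, $V$ and the Burger--Mozes groups. We do not prove soficity. Our hypothesis also excludes every infinite group with property (T).

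We now describe the proof. Suppose that the IID marks $\xi$ can be recovered from other marks $\eta$. Reveal $\eta$ one point at a time in an invariant random order, and record how much each $\eta_y$ tells us about each $\xi_x$. If this is done with suitable conditioning, then $y$ supplies at most $H(\eta_y)$ in total. One would like to say that $x$ receives $H(\xi_x)$ in total and apply the mass transport principle. The obstruction is that the order need not be discrete. Information about $\xi_x$ may then arrive without being attributable to any single point, as happens at a phase transition. The following definition rules this out.

\begin{defn}\label{atomicdef}
Let $V$ be a countable set and $h \colon V \to \RR$ a random injective function. We call $h$ \emph{atomic} if for every bounded increasing Borel function $f$ on the subsets of $V$, almost surely
\begin{equation}\label{atomic}
\lim_{t \to \infty} f(\{h \leq t\}) - \lim_{t \to -\infty} f(\{h \leq t\}) = \sum_{x \in V} \Big[ f(\{h \leq h(x)\}) - f(\{h < h(x)\}) \Big].
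\end{equation}
\end{defn}

The strategy has two steps:
\begin{enumerate}
\item Construct an atomic function on $\Pi$ whose increments have an invariant distribution, and
\item Transport information along the order that it induces.
\end{enumerate}
The Haagerup property enters only in the first step. It gives a Gaussian function whose distribution barely changes when all sufficiently distant points are raised by a fixed amount. A phase transition would single out a level of the distant points, and so none can occur.

Several ingredients come from earlier work. Computing an invariant of an IID marking through an auxiliary invariant random object is the approach to cost of \cite{AbertMellick, FMW, Mellick}. Height functions appear in the example of a group without fixed price \cite{OpenAI}, and orders were used by Poulin and Wr\'obel \cite{PoulinWrobel} to compute the cost of one-relator groups. Random orders in entropy theory go back to Kieffer \cite{Kieffer}, see also \cite{AMR}. For nonamenable groups the IID order gives \emph{upper} bounds on entropy \cite{SewardWeak, AustinPodder}. Equation \eqref{atomic} is a form of the Margulis--Russo formula. The idea of removing phase transitions with a slowly varying random field was suggested by the Aizenman--Wehr theorem \cite{AizenmanWehr} and by spatial coupling in coding theory \cite{KRU}. For the link between determinants and entropy over sofic groups, see Hayes \cite{Hayes}.

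\medskip
\textbf{Outline of paper}: Section \ref{background} fixes notation and collects the standard facts that we use. In Section \ref{heightsection} we construct the height process and prove that it is atomic. In Section \ref{entropysection} we carry out the mass transport and prove Theorem \ref{main}. Theorems \ref{countable} and \ref{determinant} are proved in Section \ref{applications}.

\section{Background}\label{background}

Throughout, $G$ is an lcscu group, possibly discrete. We fix a proper left-invariant metric on $G$ and write $B(x,R)$ for its closed balls.

\subsection{Point processes and mass transport}

A \emph{configuration} is a locally finite subset $\omega \subseteq G$. An \emph{invariant point process} is a random configuration $\Pi$ whose distribution is preserved by left translations. We always assume that its intensity is finite and nonzero. Its \emph{Palm version} $\Pi_0$ is then defined, and should be thought of as $\Pi$ conditioned to contain $0$. See \cite{AbertMellick, Mellick} for details. All of this applies equally to configurations whose points carry marks.

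\begin{thm}[Mass transport principle, see \cite{Last, AbertMellick}]
Let $T(\omega,x,y) \geq 0$ be a measurable function of a configuration $\omega$ and two of its points, with $T(g\omega, gx, gy) = T(\omega,x,y)$ for all $g \in G$. Then
\[
\EE \sum_{y \in \Pi_0} T(\Pi_0,0,y) = \EE \sum_{x \in \Pi_0} T(\Pi_0,x,0).
\]
\end{thm}

In particular, an equivariantly defined property which holds almost surely at $0$ holds almost surely at every point of $\Pi_0$.

\begin{example}
If $G = \Gamma$ is countable we may take $\Pi = \Pi_0 = \Gamma$. The principle then follows from $T(0,g) = T(g^{-1},0)$.
\end{example}

\subsection{Factor markings}

Let $(L,\lambda)$ be a standard probability space. The \emph{IID marking} of $\Pi$ gives each point $x$ an independent mark $\xi_x$ with distribution $\lambda$. Its Palm version is the IID marking of $\Pi_0$.

\begin{defn}
A \emph{factor marking} is a family $\eta_x = \Phi(x^{-1}(\Pi_0,\xi))$, $x \in \Pi_0$, where $\Phi$ is a measurable function with countable range on marked configurations containing $0$.

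It is \emph{local} if for some $R$ the function $\Phi$ depends on $\xi$ only through the marks in $B(0,R)$. It may still depend on the whole unmarked configuration.

It is \emph{generating} if $\xi_0$ is almost surely a measurable function of $\Pi_0$ and $(\eta_x)_{x \in \Pi_0}$.
\end{defn}

\begin{example}
When $\Pi = \Gamma$, factor markings correspond to countable partitions of $L^\Gamma$, and generating ones correspond to generating partitions.
\end{example}

\subsection{Entropy}

We write $H$ for Shannon entropy. The entropy $H(\lambda)$ is the supremum of the entropies of the finite partitions of $L$. It is infinite unless $\lambda$ is purely atomic. For a random variable $X$ with finitely many values we put
\[
I(X;Y \mid \F) = H(X \mid \F) - H(X \mid Y, \F).
\]
This is symmetric in $X$ and $Y$ when both take finitely many values. We use the following facts, see \cite{CoverThomas}.
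\begin{itemize}
\item $H(X \mid \F)$ decreases as $\F$ increases. By martingale convergence, $H(X \mid \F_n) \to H(X \mid \F)$ whenever $\F_n$ increases to $\F$.
\item (Fano's inequality) If $X$ takes at most $k$ values and agrees with an $\F$-measurable variable with probability at least $1-\e$, then $H(X \mid \F)$ is at most a function of $k$ and $\e$ which tends to zero with $\e$.
\item Suppose $X$ is bounded and integer valued, $w$ is uniform on $(-\frac12,\frac12)$ and independent of $(X,\F)$, and $P$ is $\F$-measurable. Then
\begin{equation}\label{maxent}
H(X \mid \F) \leq \tfrac12 \log\big( 2\pi \mathrm{e}\, \EE[(X + w - P)^2] \big).
\end{equation}
Indeed, the left side is the conditional differential entropy of $X+w-P$, and the Gaussian maximises differential entropy for a given second moment.
\end{itemize}

Given a configuration $\omega$, we write $H_\omega$ and $I_\omega$ for these quantities computed over the randomness of the IID marks on $\omega$ alone. For $A \subseteq \omega$ we write $\eta_A = (\eta_x)_{x \in A}$. An expression such as $H_\omega(X \mid \eta_A)$ is the limit of $H_\omega(X \mid \eta_{A \cap B(0,R)})$ as $R \to \infty$, and so is a Borel function of $\omega$ and $A$. When $A$ is random, we evaluate this function at $A$, and obtain a random variable.

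\subsection{Gaussian shifts}

Let $h = (h(x))_{x \in V}$ be a countable family of random variables and $Y$ one more, all centred and jointly Gaussian. Put $v_Y(x) = \EE[h(x)Y]$. For bounded Borel $F \colon \RR^V \to \RR$ and $a \in \RR$, the Cameron--Martin formula \cite[Chapter 14]{Janson} states that
\[
\EE[F(h + a v_Y)] = \EE\big[F(h) \exp(aY - \tfrac12 a^2 \EE[Y^2])\big].
\]
Differentiating gives
\begin{equation}\label{ibp}
\frac{d}{da}\Big|_{a=0} \EE[F(h + a v_Y)] = \EE[F(h) Y].
\end{equation}

\section{The height process is atomic}\label{heightsection}

From now on $G$ has the Haagerup property. Replacing the $\phi_n$ by their real parts and passing to a subsequence, we may assume that they are real and that
\[
\sum_{n \geq 1} (1 - \phi_n(g)) < \infty \quad \text{for every } g \in G.
\]

\begin{defn}
Let $\omega$ be a configuration with a chosen point $o$. For $n \geq 1$ let $Z_n$ be a centred Gaussian process on $\omega$ with $\EE[Z_n(x)Z_n(y)] = \phi_n(x^{-1}y)$. Let $W_*$ and $W_x$, $x \in \omega$, be standard Gaussians. Take all of these independent. The \emph{height process} on $\omega$ is
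\[
h(x) = W_* + W_x + \sum_{n \geq 1} \big(Z_n(x) - Z_n(o)\big).
\]
We write $x \prec y$ if $h(x) < h(y)$.
\end{defn}

The terms of the series are independent and centred, with variances $2(1-\phi_n(o^{-1}x))$, so it converges almost surely. The variables $W_x$ make $h$ almost surely injective. The differences $h(x) - h(y)$ do not involve $o$. Hence the distribution of the order $\prec$ depends only on $\omega$, and does so measurably and equivariantly.

\begin{thm}\label{heightatomic}
The height process on any configuration is atomic.
\end{thm}

\begin{example}
IID Gaussian heights on an infinite set are not atomic. Enumerate the set and let $f(A)$ be the upper density of $A$. The left side of \eqref{atomic} is then one, while every term on the right is zero.
\end{example}

The theorem rests on the following lemma. It says that, on average, the effect of raising all the points is the sum of the effects of raising each one.

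\begin{lem}\label{conservation}
Let $F \colon \RR^\omega \to \RR$ be bounded and Borel. Suppose there is $C$ such that $|F(\theta + v) - F(\theta)| \leq C \|v\|_\infty$ for all $\theta \in \RR^\omega$ and all bounded $v$. Then
\[
\frac{d}{da}\Big|_{a=0} \EE[F(h + a)] = \sum_{x \in \omega} \frac{d}{da}\Big|_{a=0} \EE[F(h + a\delta_x)].
\]
\end{lem}

\begin{proof}
For $Y$ in the linear span of the Gaussian variables used to define $h$, put $\Lambda(Y) = \EE[F(h)Y]$. By \eqref{ibp} and the hypothesis on $F$,
\begin{equation}\label{supbound}
|\Lambda(Y)| \leq C \|v_Y\|_\infty.
\end{equation}
We have $v_{W_*} = 1$ and $v_{W_x} = \delta_x$, so by \eqref{ibp} our task is to show $\Lambda(W_*) = \sum_x \Lambda(W_x)$. Applying \eqref{supbound} to finite sums $\sum \pm W_x$ shows that $\sum_x |\Lambda(W_x)| \leq C$.

Define
\[
Y_N = \frac1N \sum_{n=1}^N Z_n(o) \quad \text{and} \quad \psi_N(x) = \frac1N \sum_{n=1}^N \phi_n(o^{-1}x).
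\]
Then $v_{Y_N} = \psi_N - 1$. For finite $S \subseteq \omega$, the variable
\[
Y = W_* + Y_N - \sum_{x \in S} \psi_N(x) W_x
\]
therefore has $v_Y$ equal to zero on $S$ and to $\psi_N$ off $S$. Since $\omega$ is locally finite and each $\phi_n$ vanishes at infinity, $\|v_Y\|_\infty \to 0$ as $S$ increases to $\omega$. Thus \eqref{supbound} gives
\[
\Lambda(W_*) + \Lambda(Y_N) = \sum_{x \in \omega} \psi_N(x) \Lambda(W_x).
\]
Now let $N \to \infty$. The $Z_n(o)$ are independent standard Gaussians, so $|\Lambda(Y_N)| \leq \|F\|_\infty / \sqrt{N} \to 0$. Also $|\psi_N| \leq 1$ and $\psi_N \to 1$ pointwise. Dominated convergence finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{heightatomic}]
Let $f$ be as in Definition \ref{atomicdef}. We may assume $0 \leq f \leq 1$. Put
\[
u(t) = f(\{h \leq t\}) \quad \text{and} \quad \Delta_x = f(\{h \leq h(x)\}) - f(\{h < h(x)\}).
\]
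The function $u$ is nondecreasing, and its jump at $h(x)$ is at least $\Delta_x$. The right side of \eqref{atomic} is therefore always at most the left side, and it suffices to show that their expectations agree.

Fix a smooth compactly supported function $\chi \geq 0$ on $\RR$, and define
\[
F(\theta) = \int \chi(t) f(\{\theta \leq t\})\, dt, \qquad \theta \in \RR^\omega.
\]
For a constant $a$ we have $F(\theta + a) = \int \chi(t+a) f(\{\theta \leq t\})\, dt$, which differs from $F(\theta)$ by at most $|a| \int |\chi'|$. As $F$ is decreasing in $\theta$, the value $F(\theta + v)$ lies between $F(\theta + \|v\|_\infty)$ and $F(\theta - \|v\|_\infty)$. So $F$ satisfies the hypothesis of Lemma \ref{conservation}. Moreover,
\[
\frac{d}{da}\Big|_{a=0} \EE[F(h+a)] = \EE \int \chi'(t) u(t)\, dt = - \EE \int \chi\, du.
\]

Next fix $x \in \omega$ and condition on all the Gaussian variables except $W_x$. This fixes $h$ off $x$, and hence fixes the function
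\[
D(t) = f(\{h \leq t\} \cup \{x\}) - f(\{h \leq t\} \setminus \{x\}).
\]
As a function of $s = h(x)$, the value $F(h)$ is a constant plus $\int_s^\infty \chi(t) D(t)\, dt$. This is Lipschitz in $s$, with derivative $-\chi(s)D(s)$ for almost every $s$. The conditional distribution of $h(x)$ has a density, and $D(h(x)) = \Delta_x$ almost surely. By bounded convergence,
\[
\frac{d}{da}\Big|_{a=0} \EE[F(h + a\delta_x)] = -\EE[\chi(h(x)) \Delta_x].
\]

Lemma \ref{conservation} now yields
\[
\EE \int \chi\, du = \EE \sum_{x \in \omega} \chi(h(x)) \Delta_x.
\]
Letting $\chi$ increase to $1$, we obtain $\EE[u(\infty) - u(-\infty)] = \EE \sum_x \Delta_x$, as required.
\end{proof}

\section{Entropy of IID markings}\label{entropysection}

\subsection{Proof outline}

We use two random orders on a configuration $\omega$, independent of each other and of the marks. The first, written $<$, compares auxiliary IID uniform labels on the points. The second is the height order $\prec$. We abbreviate $\xi_{<x}$ for the marks at the points before $x$ in the first order, and $\eta_{\prec y}$ for the factor marks at the points before $y$ in the second.

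Let $\pi$ be a measurable function on $L$ with finitely many values, and put $\zeta_x = \pi(\xi_x)$. All of our results follow from one inequality.

\begin{prop}[Information inequality]\label{information}
For every local factor marking $\eta$ with finitely many values,
\[
\EE\big[ I_{\Pi_0}(\zeta_0 ; \eta \mid \zeta_{<0}) \big] \leq \EE\big[ H_{\Pi_0}(\eta_0 \mid \eta_{\prec 0}) \big].
\]
\end{prop}

Here $\eta$ without a subscript is the whole marking, and the expectations are over $\Pi_0$ and the two orders. We first deduce the main theorem by approximation.

\begin{proof}[Proof of Theorem \ref{main}]
The marks are independent, so $H_\omega(\zeta_0 \mid \zeta_{<0}) = H(\zeta_0)$. Since conditioning decreases entropy, Proposition \ref{information} gives
\begin{equation}\label{weakform}
H(\zeta_0) \leq H(\eta'_0 \mid \Pi_0) + H(\zeta_0 \mid \Pi_0, \eta')
\end{equation}
for every local factor marking $\eta'$ with finitely many values.

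Let $\eta$ be a generating factor marking, with values in $\NN$ say, and let $\e > 0$. As $\eta$ is generating, there are $k$ and $R$ with the following property. Writing $\bar\eta_x = \min(\eta_x, k)$, some function $\Psi$ of $\Pi_0$ and of the values of $\bar\eta$ in $B(0,R)$ agrees with $\zeta_0$ with probability greater than $1-\e$.

The variable $\bar\eta_0$ can be approximated in probability by functions of $\Pi_0$ and of the marks in a large ball. So there are local factor markings $\eta^{(n)}$, with values at most $k$, such that $\PP[\eta^{(n)}_0 \neq \bar\eta_0] \leq 2^{-n}$. By Borel--Cantelli, almost surely $\eta^{(n)}$ eventually agrees with $\bar\eta$ at $0$. The same then holds at every point of $\Pi_0$, and hence simultaneously at its finitely many points in $B(0,R)$.

For large $n$, the function $\Psi$ applied to $\eta^{(n)}$ thus agrees with $\zeta_0$ with probability at least $1 - 2\e$. By Fano's inequality we also have
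\[
\limsup_n H(\eta^{(n)}_0 \mid \Pi_0) \leq H(\bar\eta_0 \mid \Pi_0) \leq H(\eta_0 \mid \Pi_0).
\]
Apply \eqref{weakform} to $\eta^{(n)}$, and bound its last term by Fano's inequality. Letting $n \to \infty$ and then $\e \to 0$, we find $H(\zeta_0) \leq H(\eta_0 \mid \Pi_0)$. Taking the supremum over $\pi$ completes the proof.
\end{proof}

\subsection{Proof of the information inequality}

\begin{proof}[Proof of Proposition \ref{information}]
For points $x, y$ of a configuration $\omega$, let
\[
T(\omega,x,y) = \EE\big[ I_\omega(\zeta_x ; \eta_y \mid \zeta_{<x}, \eta_{\prec y}) \big],
\]
where the expectation is over the two orders. Their distributions are equivariant, so $T$ is a valid mass transport. We compute the mass leaving $0$ and bound the mass entering it.

Fix $\omega$ containing $0$, and fix the order $<$. For $A \subseteq \omega$ put
\[
f(A) = I_\omega(\zeta_0 ; \eta_A \mid \zeta_{<0}).
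\]
This function is bounded, increasing and Borel, and it does not depend on $h$. By martingale convergence, $f(\{h \leq t\}) \to f(\omega)$ as $t \to \infty$.

Since $\eta$ is local, only finitely many of the $\eta_y$ depend on $\xi_0$. For $t$ sufficiently negative, $\{h \leq t\}$ contains none of these points $y$. Then $\eta_{\{h \leq t\}}$ and $\zeta_{<0}$ are functions of the marks away from $0$, which are independent of $\zeta_0$. Hence $f(\{h \leq t\}) = 0$ for such $t$.

Finally, the increment of $f$ at a point $y$ is
\[
f(\{h \leq h(y)\}) - f(\{h < h(y)\}) = I_\omega(\zeta_0 ; \eta_y \mid \zeta_{<0}, \eta_{\prec y}).
\]
Applying Theorem \ref{heightatomic} and averaging over the orders, we obtain
\begin{equation}\label{massout}
\sum_{y \in \omega} T(\omega,0,y) = \EE\big[ I_\omega(\zeta_0 ; \eta \mid \zeta_{<0}) \big].
\end{equation}

For the incoming mass, fix both orders. By the symmetry of mutual information,
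\[
I_\omega(\zeta_x ; \eta_0 \mid \zeta_{<x}, \eta_{\prec 0}) = H_\omega(\eta_0 \mid \eta_{\prec 0}, \zeta_{<x}) - H_\omega(\eta_0 \mid \eta_{\prec 0}, \zeta_{\leq x}).
\]
This is the length of a subinterval of $[0, H_\omega(\eta_0 \mid \eta_{\prec 0})]$. If $x < x'$ then $\zeta_{<x'}$ includes $\zeta_{\leq x}$, so the intervals belonging to different points have disjoint interiors. Therefore
\begin{equation}\label{massin}
\sum_{x \in \omega} T(\omega,x,0) \leq \EE\big[ H_\omega(\eta_0 \mid \eta_{\prec 0}) \big].
\end{equation}
The proposition follows from \eqref{massout}, \eqref{massin} and the mass transport principle.
\end{proof}

\begin{remark}
The argument does not show that entropy decreases under factor maps, and this is false for free groups \cite{OrnsteinWeiss}. The roles of the two markings are not symmetric. We used the independence of $\xi$ and the locality of $\eta$ to see that no information about $\xi_0$ arrives from height $-\infty$.
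\end{remark}

\section{Applications}\label{applications}

In this section $\Gamma$ is a countable group with the Haagerup property and $\Pi = \Gamma$. We drop the configuration from the notation.

\subsection{Bernoulli shifts, surjunctivity and direct finiteness}

\begin{proof}[Proof of Theorem \ref{countable}]
By Theorem \ref{main}, every countable generating partition of $(L,\lambda)^\Gamma$ has entropy at least $H(\lambda)$. If $H(\lambda)$ is finite, the partition according to $\xi_0$ attains this bound. This proves (1). Rokhlin entropy is an isomorphism invariant, and bases of equal entropy give isomorphic shifts \cite{SewardIso}, so (2) follows.

Items (3) and (4) follow from (1) by \cite{SewardKrieger}, but the direct proofs are short. Let $c \colon K^\Gamma \to K^\Gamma$ be continuous, equivariant and injective. Let $\xi$ be IID uniform on $K$ and put $\eta = c(\xi)$. By compactness $\eta$ is a local factor marking, and by injectivity it determines $\xi$. Proposition \ref{information} with $\zeta = \xi$ gives
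\[
\log |K| \leq \EE[H(\eta_0 \mid \eta_{\prec 0})].
\]
As no conditional entropy of $\eta_0$ exceeds $\log |K|$, almost every order $\prec$ satisfies $H(\eta_g \mid \eta_{\prec g}) = \log |K|$ for all $g \in \Gamma$. Fix such an order. For finite $S \subseteq \Gamma$, the chain rule along $\prec$ gives
\[
H(\eta_S) \geq \sum_{g \in S} H(\eta_g \mid \eta_{\prec g}) = |S| \log |K|.
\]
So $\eta_S$ takes every value in $K^S$. The image of $c$ is therefore dense, and it is compact. This proves (3).

For (4), suppose that $ab = 1$ and $ba \neq 1$ for $n \times n$ matrices over $k[\Gamma]$. Consider the subring of $k$ generated by the coefficients of $a$ and $b$ and by the inverse of a nonzero coefficient of $ba - 1$. It is finitely generated, so its quotient by a maximal ideal is a finite field. We may thus assume that $k$ is finite. Right multiplication by $a$ is a continuous equivariant map of $(k^n)^\Gamma$, and it is injective because $ab = 1$. By (3), every $z \in (k^n)^\Gamma$ has the form $ya$, whence $zba = yaba = z$. This contradicts $ba \neq 1$.
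\end{proof}

\subsection{The determinant conjecture}

Let $J = \Gamma \times \{1,\dots,n\}$ and $J_0 = \{0\} \times \{1,\dots,n\}$. An $n \times n$ matrix over $\ZZ[\Gamma]$ acts on the real Hilbert space $\ell^2(J)$ by right convolution, commuting with left translations. For a bounded operator $B$ commuting with left translations, put $\tr B = \sum_{j \in J_0} \langle B\delta_j, \delta_j \rangle$. If $B$ is self-adjoint, its \emph{spectral measure} $\nu_B$ is defined by $\int p\, d\nu_B = \tr p(B)$ for polynomials $p$, and has total mass $n$. The Fuglede--Kadison determinant of a matrix $M$, not necessarily square, is
\[
\det M = \exp\Big( \frac12 \int_{t > 0} \log t \; d\nu_{M^*M}(t) \Big).
\]

We extend both random orders to $J$ lexicographically, with the $\Gamma$ coordinate compared first.

\begin{lem}\label{bessel}
Let $(u_j)_{j \in J}$ be pairwise orthogonal vectors in $\ell^2(J)$ of norm at most one, defined measurably and equivariantly from one of the random orders. If $B \geq 0$ is bounded and commutes with left translations, then
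\[
\EE \sum_{j \in J_0} \langle B u_j, u_j \rangle \leq \tr B.
\]
\end{lem}

\begin{proof}
By mass transport and Bessel's inequality, the left side is
\[
\EE \sum_{j \in J_0} \sum_{i \in J} \langle u_j, B^{1/2}\delta_i \rangle^2 = \EE \sum_{i \in J_0} \sum_{j \in J} \langle u_j, B^{1/2}\delta_i \rangle^2 \leq \sum_{i \in J_0} \|B^{1/2}\delta_i\|^2 = \tr B. \qedhere
\]
\end{proof}

Fix a self-adjoint $n \times n$ matrix $A$ over $\ZZ[\Gamma]$ with spectral measure $\nu$, and an integer $N \geq 2$. Let $(\xi_j)_{j \in J}$ be IID uniform on $\{1,\dots,N\}$ and let $\eta = A\xi$. Grouping the $n$ coordinates at each group element, $\eta$ is a local factor marking with finitely many values. Proposition \ref{information} and the chain rule give
\begin{equation}\label{vectorform}
\EE \sum_{j \in J_0} I(\xi_j ; \eta \mid \xi_{<j}) \leq \EE \sum_{j \in J_0} H(\eta_j \mid \eta_{\prec j}).
\end{equation}
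We estimate the two sides in turn.

\begin{lem}\label{lower}
The left side of \eqref{vectorform} is at least $(n - \nu(\{0\})) \log N$.
\end{lem}

\begin{proof}
Let $K_j$ be the space of vectors in $\ker A$ which vanish at every $i < j$. Let $u_j$ be the projection of $\delta_j$ onto $K_j$, normalised to have norm one if it is nonzero. If $j < j'$, then $u_{j'}$ lies in $K_j$ and vanishes at $j$, so it is orthogonal to $u_j$. Apply Lemma \ref{bessel} with $B$ the projection onto $\ker A$. It shows that the expected number of $j \in J_0$ with $u_j \neq 0$ is at most $\nu(\{0\})$.

Suppose $u_j = 0$. Then $\delta_j$ lies in $K_j^\perp$, which is the closed span of the vectors $A\delta_i$ for $i \in J$ and the vectors $\delta_i$ for $i < j$. The map $v \mapsto \sum_i v(i)(\xi_i - \EE\xi_i)$ is continuous from $\ell^2(J)$ to $L^2$, and sends $A\delta_i$ to $\eta_i - \EE\eta_i$. Hence $\xi_j$ is a function of $\eta$ and $\xi_{<j}$, and $I(\xi_j ; \eta \mid \xi_{<j}) = \log N$.
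\end{proof}

The next estimate is of Szeg\H{o} type, compare \cite{Arveson}. Put $c = \frac12 \log(\pi \mathrm{e}/6)$.

\begin{lem}\label{upper}
The right side of \eqref{vectorform} is at most $cn + \frac12 \int \log(1 + N^2t^2)\, d\nu(t)$.
\end{lem}

\begin{proof}
Fix the order $\prec$. For $s \geq 0$ put $B_s = 1 + sA^2$ and
\[
\rho_j(s) = \min\big\{ \langle B_s v, v \rangle : v \in \delta_j + \ell^2(\{i : i \prec j\}) \big\}.
\]
Let $(w_i)_{i \in J}$ be IID uniform on $(-\frac12,\frac12)$ and independent of $\xi$. The process $\eta + w$ has covariance operator $\frac1{12} B_{N^2-1}$. The best affine predictor $P$ of $\eta_j + w_j$ from the earlier terms therefore has mean square error $\frac1{12}\rho_j(N^2-1) \leq \frac1{12}\rho_j(N^2)$. Conditioning on $w_{\prec j}$ as well as $\eta_{\prec j}$ does not change the entropy of $\eta_j$, so \eqref{maxent} gives
\begin{equation}\label{prediction}
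H(\eta_j \mid \eta_{\prec j}) \leq c + \tfrac12 \log \rho_j(N^2).
\end{equation}

The function $\rho_j$ is a minimum of affine functions of $s$. It is concave and Lipschitz, with $\rho_j(0) = 1$. Let $v_j$ be the unique minimiser at $s$. Wherever $\rho_j$ is differentiable, its derivative is $\langle A^2 v_j, v_j \rangle$. By minimality, $B_s v_j$ is orthogonal to $\ell^2(\{i : i \prec j\})$, which contains $v_i$ for every $i \prec j$. The vectors $u_j = B_s^{1/2} v_j / \sqrt{\rho_j(s)}$ are thus orthonormal, and
\[
\frac{d}{ds} \log \rho_j(s) = \langle A^2 B_s^{-1} u_j, u_j \rangle
\]
for almost every $s$. Integrating and using Lemma \ref{bessel}, we get
\[
\EE \sum_{j \in J_0} \log \rho_j(N^2) \leq \int_0^{N^2} \tr(A^2 B_s^{-1})\, ds = \int \log(1 + N^2t^2)\, d\nu(t).
\]
Together with \eqref{prediction}, this proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{determinant}]
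Combine \eqref{vectorform} with Lemmas \ref{lower} and \ref{upper}, and subtract $(n - \nu(\{0\}))\log N$ from both sides. The result is
\[
0 \leq cn + \frac12 \int_{t \neq 0} \log(N^{-2} + t^2)\, d\nu(t).
\]
Letting $N \to \infty$, monotone convergence gives
\[
\int_{t \neq 0} \log |t| \, d\nu(t) \geq -cn.
\]
This holds for every self-adjoint $n \times n$ matrix $A$ over $\ZZ[\Gamma]$, with the same constant $c$. Given a matrix $M$, apply it to $A = (M^*M)^m$, where $n$ is the size of $M^*M$. We obtain $2m \log \det M \geq -cn$ for every $m \geq 1$, and so $\det M \geq 1$.
\end{proof}

\end{document}
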